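\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pp}{\partial}
\newcommand{\veps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title[Zero kinetic undercooling limits]{Zero kinetic undercooling limits in the multidimensional supercooled Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
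In one spatial dimension, vanishing kinetic undercooling selects a solution of the supercooled Stefan problem. We show that in every dimension $d\ge2$ it selects nothing, and that the Stefan condition survives only as an inequality. A smooth front is a zero kinetic undercooling limit, with initial interfaces converging in $C^\infty$, if and only if it moves at least as fast as the Stefan condition prescribes. Moreover, for a Baire generic smooth initial interface, kept fixed, all such fronts occur as subsequential limits, and along a further subsequence the entire liquid turns instantaneously into a mush at the freezing point. The initial undercooling is smooth, vanishes near the interface, and may be arbitrarily small. The proof combines a regularity theorem for an obstacle problem with rapidly oscillating latent heat and a maximum principle for a problem in which the temperature evolves forward and the interface backward in time.
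\end{abstract}

\maketitle

%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%

The freezing of a liquid cooled below its equilibrium freezing point is described by the supercooled Stefan problem. \textsc{Sherman} \cite{She} found that the freezing rate can become infinite in finite time, and \textsc{Mullins} and \textsc{Sekerka} \cite{MS} that in several dimensions the interface is unstable. A classical remedy is kinetic undercooling (see \cite{Vis,DHOX}): the interface is undercooled by $\veps$ times its velocity, which bounds the velocity by a multiple of $1/\veps$. One hopes to identify the physically correct solution of the original problem by sending $\veps$ to zero.

\medskip

In one dimension this hope is justified. \textsc{Baker} and \textsc{Shkolnikov} \cite{BS} proved that, for a liquid which is not hypercooled, the regularized free boundaries converge to the probabilistic solution of \cite{DNS,LS}. See \cite{HM} for an extension, and \cite{Mun,BH} for recent results on the limiting problem.

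\medskip

In higher dimensions, weak solutions have been obtained from obstacle problems by \textsc{DiBenedetto} and \textsc{Friedman} \cite{DF} and from optimal stopping in \cite{KK,CKK}. Their structure is studied in \cite{CKM,EKM}. They are not unique, so the question of selection is even more pressing there. Rigorous results on vanishing regularization concern the stable sign of the temperature \cite{HS} or a linear model problem \cite{PSS}. For the unstable sign there are two warnings. Asymptotic and numerical work suggests that a small surface tension is a singular perturbation of smooth Hele-Shaw flows \cite{ST}. In addition, \textsc{Nadtochiy}, \textsc{Shkolnikov} and \textsc{Zhang} \cite{NSZ} showed that the scaling limits of a planar aggregation process obey the Stefan condition with an inequality, which can be strict.

\medskip

This paper determines the smooth fronts that arise as zero kinetic undercooling limits in dimensions $d\ge2$. They are exactly the fronts satisfying that inequality, and a single generic initial condition produces all the fronts that start from it.

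\medskip

We work on the torus $\TT=\R^d/\mathbb{Z}^d$. The solid occupies a closed set $S_t$, the liquid occupies $\Omega_t=\TT\setminus S_t$, and $u\ge0$ is the undercooling, extended by zero to the solid. Let $n$ be the unit normal of $\Gamma_t=\pp S_t$ pointing into the liquid and $V$ the normal velocity. The one-phase supercooled Stefan problem is
\begin{equation}\label{stefan}
\begin{cases}
\;\pp_tu=\Delta u\;\;\text{in}\;\;\Omega_t,\quad u(0,\cdot)=f,\\
\;u=0\;\;\text{and}\;\;V=\pp_nu\;\;\text{on}\;\;\Gamma_t,
\end{cases}
\end{equation}
and the problem with kinetic undercooling $\veps>0$ is
\begin{equation}\label{reg}
\begin{cases}
\;\pp_tu_\veps=\Delta u_\veps\;\;\text{in}\;\;\TT\setminus S^\veps_t,\quad u_\veps(0,\cdot)=f,\\
\;u_\veps=\veps V_\veps\;\;\text{and}\;\;(1-u_\veps)V_\veps=\pp_nu_\veps\;\;\text{on}\;\;\pp S^\veps_t.
\end{cases}
\end{equation}
These are the equations of \cite{BS}, in units in which the diffusivity and the latent heat equal $1$. Throughout, we fix $f\in C^\infty(\TT)$ with $0\le f<1$ and $\varnothing\ne\supp f\ne\TT$. A \emph{seed} is the closure $S$ of a non-empty smooth open set such that $\TT\setminus S$ is connected and contains $\supp f$. Thus, as for the regularized data in \cite{BS}, the liquid is not hypercooled and its initial undercooling vanishes near the interface. We give the set $\mathcal S$ of seeds the $C^\infty$ topology. It is locally homeomorphic to $C^\infty(\pp S)$ via normal graphs, and hence a Baire space.

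\medskip

For non-integer $j$, we write $C^j$ for the parabolic H\"older class of order $j$ in space and $j/2$ in time. Solutions of \eqref{reg} are always classical: the interface is locally a $C^{7/2}$ graph and $u_\veps$ is $C^{7/2}$ up to the boundary. We call \eqref{reg} \emph{uniquely solvable} on $[0,T]$ if it has a solution on $[0,T]$ of which every solution on any $[0,t]\subset[0,T]$, with the same seed, is the restriction.

\medskip

A \emph{front} is a family $(S_t)_{t\in[0,T]}$ obtained from a seed $S_0$ by a $C^\infty$ isotopy of $\TT$, with $V\ge0$. Its \emph{temperature} $U$ solves the heat equation in $\Omega_t$ with $U(0,\cdot)=f$ and $U=0$ on $S_t$. The front is a \emph{classical solution} of \eqref{stefan} if $V=\pp_nU$. We call it \emph{admissible} if
\begin{equation}\label{adm}
V\ge\pp_nU\;\;\text{on}\;\;\Gamma_t,\;\;t\in[0,T].
\end{equation}
In this case $V>0$ for $t>0$ by Hopf's lemma, so every point of $S_T\setminus S_0$ lies on exactly one $\Gamma_t$, and $\nu:=\pp_nU/V$ is a function from $S_T\setminus S_0$ to $(0,1]$. Our main result is the following.

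\begin{thm}\label{thm:main}
Let $d\ge2$.
\begin{enumerate}[(a)]
\item Consider a front on $[0,T]$ starting from an arbitrary seed $S$. It is admissible if and only if there exist seeds $S_0^\veps\to S$ in $C^\infty$ and, for all small $\veps>0$, solutions of \eqref{reg} on $[0,T]$ starting from $S_0^\veps$ such that
\begin{equation}\label{convu}
u_\veps\to U\;\;\text{uniformly on}\;\;[0,T]\times\TT.
\end{equation}
In this case, for every $t\in[0,T]$,
\begin{equation}\label{convchi}
\one_{S_t^\veps}\to\one_S+\nu\,\one_{S_t\setminus S}\;\;\text{weakly-$*$ in}\;\;L^\infty(\TT).
\end{equation}
\item There is a dense $G_\delta$ set $\mathcal G\subset\mathcal S$ with the following property. For every $S\in\mathcal G$, every $T>0$ and every admissible front on $[0,T]$ starting from $S$, there is a sequence $\veps_k\downarrow0$ along which \eqref{reg}, with the fixed seed $S$, is uniquely solvable on $[0,T]$ and \eqref{convu}, \eqref{convchi} hold.
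\end{enumerate}
\end{thm}

\begin{coro}\label{cor}
Let $d\ge2$ and consider \eqref{reg} with a fixed seed $S\in\mathcal G$.
\begin{enumerate}[(a)]
\item For every $c>0$ there are $T>0$ and $\veps_k\downarrow0$ such that $u_{\veps_k}$ converges uniformly on $[0,T]\times\TT$ to the temperature of the front advancing at the constant speed $c$. The limiting solid fraction lies strictly between $0$ and $1$ throughout $S_T\setminus S$.
\item There are $\veps_k\downarrow0$ and $t_k\downarrow0$ such that \eqref{reg} with $\veps=\veps_k$ is uniquely solvable on $[0,t_k]$, and
\[
\|u_{\veps_k}(t_k,\cdot)\|_{L^1}\to0,\qquad \one_{S^{\veps_k}_{t_k}}\to\one_S+f\;\;\text{weakly-$*$}.
\]
\end{enumerate}
\end{coro}

By part (a), the zero kinetic undercooling limit generically exists on no time interval, and it has limit points that are not even weak solutions of \eqref{stefan}. Part (b) describes instantaneous recalescence: in vanishing time, fine fingers of solid fill the liquid and release just enough latent heat to bring it to the freezing point. Only classical solutions are involved, so the conclusions apply to every weak formulation of \eqref{reg} that agrees with classical solutions while they exist. We stress that genericity is meant in the sense of Baire category. We make no claim about the limit for a prescribed seed, such as an analytic one, or about models with surface tension.

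\medskip

Theorem \ref{thm:main} resembles the results of convex integration, in which subsolutions of an ill-posed equation are weak limits of weak solutions (see \cite{DLS,CCF}). Here, however, the approximating objects are unique classical solutions of the regularized problem, and all oscillations must be created by its dynamics. The following proof explains how the paper is organized.

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:main}.}
Proposition \ref{prop:nec} shows that \eqref{convu} implies \eqref{adm} and \eqref{convchi}. For the converse, Section \ref{sec:aux} introduces an auxiliary obstacle problem. With its help, Proposition \ref{prop:fing} approximates an admissible front by classical solutions of \eqref{stefan} that grow thin fingers from $C^\infty$-close seeds. Proposition \ref{prop:shadow}, which rests on the linear theory of Section \ref{sec:lin}, approximates each classical solution of \eqref{stefan} by solutions of \eqref{reg}, for all small $\veps$. A diagonal argument then gives (a). Part (b) is derived from the same two propositions in Proposition \ref{prop:baire}. \qed

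\medskip

\noindent\textbf{Conventions.} We parametrize a moving interface by $X(t,\cdot):\Gamma\to\Gamma_t$, where $\Gamma=\Gamma_0$ and $\pp_tX=Vn$. Functions on the interface are viewed as functions of $(t,y)\in[0,T]\times\Gamma$. With $J$ the area element and $H=\dv_{\Gamma_t}n$, one has $\pp_tJ=HVJ$ and $\pp_tn=-\nabla_{\Gamma_t}V$. A smooth function is \emph{flat} if it vanishes to infinite order at $t=0$. Since $f=0$ near the seed, the temperature of a front is smooth up to the boundary, its derivatives on the interface are flat, and it depends smoothly on smooth parameters. We use the linear parabolic theory of \cite{LSU,Lie} freely, as well as Glaeser's inequality
\begin{equation}\label{glaeser}
|\nabla h|^2\le C\,\|\nabla^2h\|_\infty\,h\quad\text{for}\;\;0\le h\in C^2(\Gamma).
\end{equation}

%%%%%%%%%%%%%
\section{Properties of the limit points}
%%%%%%%%%%%%%

We first record what the limit always retains. In the system \eqref{relaxed} below, the constraint $\chi\in\{0,1\}$ of the weak formulation of \eqref{stefan} is missing.

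\begin{prop}\label{prop:nec}
Consider solutions of \eqref{reg} on $[0,T]$ along a sequence $\veps\downarrow0$. Every weak-$*$ limit point $(u,\chi)$ of $(u_\veps,\one_{S^\veps_t})$ satisfies
\begin{equation}\label{relaxed}
\pp_t(u+\chi)=\Delta u,\quad u\ge0,\quad0\le\chi\le1,\quad\pp_t\chi\ge0,\quad u\chi=0.
\end{equation}
If $S^\veps_0\to S$ and \eqref{convu} holds for a front starting from $S$, then \eqref{adm} and \eqref{convchi} hold.
\end{prop}

\noindent\textbf{Proof.} The boundary conditions give $\veps\pp_nu_\veps=u_\veps(1-u_\veps)$. Hence $0\le u_\veps\le\|f\|_\infty$ by the maximum principle, $V_\veps\ge0$, and $\int_0^T\!\int_{\pp S_t^\veps}u_\veps=\veps|S_T^\veps\setminus S_0^\veps|\le\veps$. For $\varphi\in C^\infty(\TT)$, the time derivative of $\int(u_\veps+\one_{S^\veps_t})\varphi$ equals $\int u_\veps\Delta\varphi+\int_{\pp S^\veps_t}u_\veps\pp_n\varphi$. Therefore,
\begin{equation}\label{balance}
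\bigg|\int\big(u_\veps(t)+\one_{S_t^\veps}-f-\one_{S_0^\veps}\big)\varphi-\int_0^t\!\!\int u_\veps\Delta\varphi\,\bigg|\le\veps\|\nabla\varphi\|_\infty.
\end{equation}
This proves all of \eqref{relaxed} except $u\chi=0$.

Testing the equation with $u_\veps$ bounds $\nabla u_\veps$ in $L^2$ of the liquid, so $u_\veps$ is bounded in $L^1([0,T];BV(\TT))$. Let $\chi_\veps=\one_{S^\veps_t}$ and let a superscript $h$ denote spatial mollification at scale $h$. Since $u_\veps\chi_\veps=0$, we have $\iint u_\veps\chi_\veps^h=\iint(u_\veps^h-u_\veps)\chi_\veps\le Ch$. For fixed $h$, the functions $\chi^h_\veps$ are uniformly Lipschitz in $x$ and monotone in $t$, hence precompact in $L^1$. Letting $\veps\downarrow0$ and then $h\downarrow0$ yields $u\chi=0$.

\medskip

The temperature of a front satisfies
\begin{equation}\label{flux}
\int(U(t)-f)\varphi+\int_0^t\!\!\int_{\Gamma_s}\varphi\,\pp_nU=\int_0^t\!\!\int U\Delta\varphi.
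\end{equation}
Under \eqref{convu}, a comparison with \eqref{balance} shows that $(\one_{S^\veps_t}-\one_{S_0^\veps})\,\dd x$ converges to the image under $X$ of the measure $\pp_nU\,J\,\dd y\,\dd s$ on $[0,t]\times\Gamma$. This image is thus dominated by Lebesgue measure. By the area formula, $\int_E\pp_nU\,J\le|X(E)|\le\int_EVJ$ for all compact $E\subset[0,T]\times\Gamma$, which is \eqref{adm}. The density of the image is then $\nu\one_{S_t\setminus S}$. \qed

%%%%%%%%%%%%%
\section{Auxiliary problem}\label{sec:aux}
%%%%%%%%%%%%%

As in \cite{DF,KK}, we produce solutions of \eqref{stefan} by prescribing where the latent heat is to be released, in place of the initial interface. For $g\in L^\infty(\TT)$ and $w^0\ge0$ with $\Delta w^0\in L^\infty(\TT)$, consider the obstacle problem
\begin{equation}\label{obst}
\min\{w,\,\pp_tw-\Delta w+g\}=0\;\;\text{on}\;\;(0,\infty)\times\TT,\qquad w(0,\cdot)=w^0.
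\end{equation}
It has a unique solution that is locally in $W^{1,2}_p$ for all $p<\infty$. The solution satisfies $\Delta w-\pp_tw=g\one_{\{w>0\}}$, and the comparison principle holds (see \cite[Chapter 1]{Fri}). The stationary problem $\min\{w^0,h-\Delta w^0\}=0$ is likewise solvable when $h\in L^\infty(\TT)$ and $\int h>0$. Its solution lies below every $z\ge0$ with $\Delta z\le h$. Indeed, $(w^0-z)_+$ is subharmonic, hence constant, and a positive constant would force $\int h=0$.

\medskip

We need the following known facts. For (a) and (b) see \cite[Sections 5--7 and 13--15]{CPS}, and also the summary in \cite[Section 2.1]{EKM}. Part (c) is a consequence of the uniform estimates at regular points in \cite{Caf,KN}.

\begin{prop}\label{prop:known}
Let $w\ge0$ solve $\Delta w-\pp_tw=\one_{\{w>0\}}$ in an open set $D\ni(t_0,x_0)$.
\begin{enumerate}[(a)]
\item If $(t_0,x_0)\in\overline{\{w>0\}}$ and $[t_0-r^2,t_0]\times\overline{B_r(x_0)}\subset D$, then the maximum of $w$ on this cylinder is at least $r^2/(2d+1)$.
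\item If $(t_0,x_0)\in\pp\{w>0\}$, then $r^{-2}w(t_0+r^2t,x_0+rx)$ converges on $\{t\le0\}$, along a sequence $r\downarrow0$, either to $\frac12(x\cdot e)_+^2$ with $|e|=1$ or to a polynomial $-at+\frac12x\cdot Mx$ with $a+\operatorname{tr}M=1$. In the first case the point is called \emph{regular}. Near a regular point, $\{w>0\}$ is the region above a graph in the direction $e$ that is $C^\infty$ in space and time, and $w$ is smooth up to this graph.
\item Let time-independent solutions $w_k$ converge uniformly to $w$ in a neighborhood of a seed $S=\{w=0\}$. Then, within a smaller neighborhood of $S$, the sets $\{w_k=0\}$ are eventually smooth and converge to $S$ in $C^\infty$.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:link}
Suppose that $\{w^0=0\}$ is a seed, that $g=1$ and $f=0$ in an open neighborhood $O$ of it, and that $\Delta w^0=g\one_{\{w^0>0\}}-f$. Extend the solution of \eqref{obst} by $w^0$ to $t<0$, so that it solves the obstacle problem also in $\R\times O$, and put $u=-\pp_tw$.
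\begin{enumerate}[(a)]
\item One has $0\le u\le\|f\|_\infty$, and $u$ solves the heat equation in $\{w>0,\,t>0\}$ with the initial value $f$. If $g\ge0$, then $u$ is subcaloric in $\{t>0\}\cup(\R\times O)$.
\item If every $(t,x)\in\pp\{w>0\}$ with $t\in[0,T]$ is regular, with $x\in\inte\{g=1\}$, then the sets $\{w(t,\cdot)=0\}$, $t\in[0,T]$ form a classical solution of \eqref{stefan} with temperature $u$.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof.} Comparison gives $w^0-t\|f\|_\infty\le w(t)\le w^0$. Comparing $w$ with its time translates we get the bounds on $u$. In $\{w>0,\,t>0\}$ we have $(\pp_t-\Delta)(w-w^0)=-f$, which yields the equation and the initial value of $u$. If $g\ge0$, then $g\one_{\{w>0\}}$ is non-increasing in $t$, so $u$ is subcaloric. In (b), we have $w=|\nabla w|=0$ on a smooth moving boundary. Hence $u=0$ and $\pp_n^2w=1$ there, and differentiating $\nabla w(t,X(t,y))=0$ in $t$ gives $V=\pp_nu$. \qed

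\medskip

Next, we put admissible fronts into a convenient form. For a front and a smooth $\rho$ on $[0,T]\times\Gamma$, let $L\rho$ be the derivative of $\pp_nU-V$ under the displacement $X+\theta\rho n$ at $\theta=0$. Explicitly,
\begin{equation}\label{Ldef}
L\rho=\pp_nv+\rho\,\pp_n^2U-\pp_t\rho,
\end{equation}
where $v$ is caloric in $\Omega_t$, with $v(0,\cdot)=0$ and $v=-\rho\,\pp_nU$ on $\Gamma_t$.

\begin{lem}\label{lem:strict}
Every admissible front on $[0,T]$ is a $C^\infty$ limit of fronts with the same seed, each of which extends to a longer time interval and satisfies $V>\pp_nU$ there.
\end{lem}

\noindent\textbf{Proof.} Take $\rho=e^{\Lambda t}-1$ with $\Lambda\ge1$. The $C^{3/2}$ estimate for the Dirichlet problem on $[0,t]$ gives $|\nabla v(t,\cdot)|\le C\Lambda^{3/4}e^{\Lambda t}$. Hence $L\rho\le(C\Lambda^{3/4}-\Lambda)e^{\Lambda t}<0$ for large $\Lambda$. The front displaced by $\theta\rho$ thus satisfies $V>\pp_nU$ on $[0,T]$ for small $\theta>0$. Any smooth extension of it does so for slightly longer. \qed

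\begin{lem}\label{lem:prep}
Let an admissible front on $[0,T]$, a neighborhood $\mathcal N$ of its seed, and $\gamma>0$ be given. Then there are $0<\tau<T<T_2$ and a family $(S_t)_{t\in[0,T_2]}$ with $S_0\in\mathcal N$ such that:
\begin{enumerate}[(i)]
\item its temperature is within $\gamma$ of the given one on $[0,T]\times\TT$;
\item on $[0,\tau]$, it is a classical solution of \eqref{stefan};
\item on $[\tau,T_2]$, it is smooth with $V>0$, and $\nu=\pp_nU/V$ is a continuous function from $[\tau,T_2]\times\Gamma$ to $(0,1)$ with bounded $y$-derivatives of all orders.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof.} By Lemma \ref{lem:strict} we may start from a front $(\Sigma_t)_{t\in[0,T_2]}$ with $V>\pp_nU$. After applying a diffeomorphism close to the identity, we may also assume that $\pp\Sigma_0$ is real analytic. The Cauchy-Kovalevskaya theorem gives a solution of $\Delta w^0=1$ near $\pp\Sigma_0$ with zero Cauchy data. Extend it to a smooth positive function on $\TT\setminus\Sigma_0$, and set $w^0=0$ on $\Sigma_0$. Let $g=1$ on $\Sigma_0$ and $g=f+\Delta w^0$ elsewhere. The points of $\{0\}\times\pp\Sigma_0$ are regular for the function $w$ of Lemma \ref{lem:link}. For small times all free boundary points are close to this set, and hence regular. We obtain a classical solution $(\Sigma'_t)$ of \eqref{stefan} with $\Sigma'_0=\Sigma_0$, for a short time.

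\medskip

Choose diffeomorphisms $\Phi_\tau$ with $\Phi_\tau(\Sigma_\tau)=\Sigma'_\tau$ and $\Phi_\tau\to\mathrm{id}$ in $C^\infty$ as $\tau\downarrow0$. Put $S_t=\Sigma_t'$ for $t\le\tau$ and $S_t=\Phi_\tau(\Sigma_t)$ for $t\ge\tau$. These families are smooth in space and Lipschitz in time, uniformly in $\tau$. After pulling back to a fixed cylinder, $W^{1,2}_p$ estimates bound their temperatures and all tangential derivatives thereof in $C^{3/2}$, uniformly in $\tau$. So $U$ and $\pp_nU$ converge uniformly to the corresponding functions for $(\Sigma_t)$ as $\tau\downarrow0$. This gives (i) and $\nu<1$ on $[\tau,T_2]$ for small $\tau$. Finally, $\nu>0$ by Hopf's lemma. \qed

%%%%%%%%%%%%%
\section{Classical solutions with thin fingers}\label{sec:fing}
%%%%%%%%%%%%%

\begin{prop}\label{prop:fing}
Let $d\ge2$. Given an admissible front on $[0,T]$, a neighborhood $\mathcal N$ of its seed, and $\gamma>0$, there is a classical solution of \eqref{stefan} on $[0,T]$ whose seed lies in $\mathcal N$ and whose temperature is uniformly within $\gamma$ of that of the front.
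\end{prop}

It suffices to approximate a family as in Lemma \ref{lem:prep}. We fix one for the rest of the section, as well as $T_1\in(T,T_2)$. Define
\[
w(t,x)=\int_t^{T_2}U(s,x)\,\dd s,\qquad g=\one_{S_\tau}+\nu\,\one_{S_{T_2}\setminus S_\tau}+U(T_2,\cdot).
\]
For $t<T_2$ we have $\{w(t)>0\}=\Omega_t$ and, by \eqref{flux}, $\Delta w-\pp_tw=g\one_{\Omega_t}$. Thus $w$ solves \eqref{obst} on $[0,T_2)$, and $w(0)$ solves the stationary problem with $h=g-f$, where $\int h=|S_0|>0$. Moreover,
\begin{equation}\label{quad}
w(t,x)\ge c\,\dist(x,S_t)^2,\quad t\in[0,T].
\end{equation}
For $t\le\tau/2$ this holds because $w(t)$ is smooth up to $\Gamma_t$, with $\pp_n^2w=1$ there. For $t\ge\tau/2$ it follows from Hopf's bound $U(s,x)\ge c\dist(x,S_s)$, $s\in[\tau/2,T_2]$ and the boundedness of $V$.

\medskip

We replace the fraction $\nu$ by the indicator function of a union of fingers of width of order $\ell$, where $1/\ell\in\mathbb N$. The error in the potential has to be $O(\ell^2)$, without a logarithmic loss. This is why the fingers are hollow. Fix $\zeta\in C_c^\infty(\inte S_{T_2};[0,1])$ with $\zeta=1$ on $S_{T_1}$.

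\begin{lem}\label{lem:design}
For small $\ell$, there are closed sets $K_\ell\supset S_{\tau/2}$ with the following properties.
\begin{enumerate}[(i)]
\item If $x_\ell\to x_0\in S_T$, then along a subsequence $(K_\ell-x_\ell)/\ell$ converges locally smoothly to a closed set $K$ with smooth boundary, which fills a fixed positive proportion of every ball of large radius. If $x_0\in\inte S_\tau$, then $K=\R^d$. Otherwise, $K-se\subset K$ for all $s>0$, where $e$ is the normal $n$ at $x_0$ of the interface passing through $x_0$.
\item The closure of every component of $\inte S_{T_1}\setminus K_\ell$ meets $\Gamma_{T_1}$.
\item Let $g_\ell=g+\zeta(\one_{K_\ell}-g)$ and let $G$ be the Green's function of $\TT$. Then
\[
\|G*(g_\ell-g)\|_\infty+\Big|\int(g_\ell-g)\Big|\le C\ell^2.
\]
\end{enumerate}
\end{lem}

\noindent\textbf{Proof. Step 1: cross-sections.} Let $Q=[-\frac12,\frac12]^{d-1}$, and let $I\subset(0,1)$ be a compact interval containing the range of $\nu$ in its interior. We claim that there are an even integer $q$ and smooth functions $0<r_1<r_2<\frac12$ of $\lambda\in I$ such that $A_\lambda=\{r_1\le|y|_q\le r_2\}$ satisfies
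\begin{equation}\label{moments}
\int_Q(\one_{A_\lambda}-\lambda)\,P=0\;\;\text{for all polynomials $P$ of degree at most $2$}.
\end{equation}
Here $|\cdot|_q$ is the $q$-norm. By symmetry, only $P=1$ and $P=|y|^2$ matter. The integral of $|y|^2$ over the $q$-ball of volume $p$ is $\gamma_qp^a$, where $a=1+\frac2{d-1}$ and $\gamma_q\to\gamma_\infty=\int_Q|y|^2$ as $q\to\infty$. So the volume $p$ of the inner ball has to solve $(p+\lambda)^a-p^a=\lambda\gamma_\infty/\gamma_q$. The left-hand side has a positive derivative in $p$, is less than $\lambda$ at $p=0$, and exceeds $\lambda$ at $p=1-\lambda$. Hence, for large $q$, there is a smooth solution $p(\lambda)$, with $p$ and $1-p-\lambda$ bounded away from $0$ uniformly in $q$. The volume of $\{|y|_q\le\frac12\}$ tends to $1$, and the claim follows.

\medskip

\noindent\textbf{Step 2: rounded bases.} Fix a continuous non-increasing $\beta:[0,\infty)\to[0,\infty)$ that vanishes on $[1,\infty)$ and for which the planar set $\{\sigma\le0\}\cup\{\sigma>0,\,r\le\beta(\sigma)\}$ has a smooth boundary. Take $\beta(0)<\min\{r_1,\frac12-r_2\}$ on $I$. In $Q\times\R$, put
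\[
F_\lambda=\{\sigma\le-1\}\cup\Big\{\sigma>-1,\;\;r_1-\beta\big(\tfrac{\sigma+1}h\big)\le|y|_q\le r_2+\beta\big(\tfrac{\sigma+1}h\big)\Big\}.
\]
The part of the second set outside $A_\lambda\times\R$ has volume proportional to $h$. We choose $h=h(\lambda)$ to make this volume $1-\lambda$, and let $R=\max_Ih$. Then
\begin{equation}\label{base}
E_\lambda:=\one_{F_\lambda}-\one_{\{\sigma\le0\}}-\one_{A_\lambda\times(0,\infty)}
\end{equation}
is supported in $\{-1\le\sigma\le R\}$, is even in $y$, and integrates to zero.

\medskip

\noindent\textbf{Step 3: assembly.} Triangulate $\Gamma$ smoothly. Split each simplex into the regions in which one barycentric coordinate is the largest. Each region is parametrized smoothly by a closed cube, through the ratios of the other coordinates to the largest one. Divide these finitely many cubes into cells $y_i+\ell Q$.

Let $\kappa\in C_c^\infty((R,R+1))$ have integral $1$ and vanishing first and second moments, and write $\kappa_\ell=\kappa(\cdot/\ell)/\ell$. Set
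\[
\nu_i(s)=\nu(s,y_i),\qquad b_i=(\nu_i-\nu_i(\tau))\one_{\{s>\tau\}},\qquad\lambda_i=\nu_i(\tau)+\kappa_\ell*b_i.
\]
Then $\lambda_i$ is constant for $s\le\tau+R\ell$. By the uniform continuity of $\nu$, the functions $\lambda_i-\nu_i$ and $(\ell\pp_s)^k\lambda_i$, $k\ge1$ tend to zero uniformly. Extend $X|_{[\tau,T_2]\times\Gamma}$ smoothly to $s$ slightly less than $\tau$, so that $(s,y)$ are coordinates. Let $K_\ell$ consist of $S_\tau\setminus X((\tau-\ell,\tau]\times\Gamma)$ and of the points $X(s,y)$ with $s\in[\tau-\ell,T_2]$, $y\in y_i+\ell Q$ and
\[
\Big(\frac{y-y_i}\ell,\frac{s-\tau}\ell\Big)\in F_{\lambda_i(s)}.
\]
Near the walls of all cells $K_\ell$ equals $\{s\le\tau-\ell\}$, so the pieces fit together smoothly. Each $F_\lambda$ is mapped into itself by downward translations, the $\lambda_i$ become constant at scale $\ell$, and $\pp_sX=Vn$. This gives (i) and (ii).

\medskip

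\noindent\textbf{Step 4: the potential.} Let $G_\ell$ be a radial mollification of $G$ at scale $\ell$. Then $\|G-G_\ell\|_{L^1}\le C\ell^2$, so we may replace $G$ by $G_\ell$. Fix $x\in\TT$ and let $\varphi(s,y)$ be the product of $G_\ell(x-X)$, $\zeta(X)$ and the Jacobian of the coordinates. With $r=|x-X|+\ell$,
\[
|\varphi|\le Cr^{3/2-d},\qquad|\nabla^k\varphi|\le Cr^{2-d-k},\;\;k=1,2,3.
\]
Over the cell $y_i+\ell Q$, with $E_\lambda$ and $\one_{A_\lambda}$ evaluated in the rescaled variables,
\[
\one_{K_\ell}-g=E_{\lambda_i}+\big[(\one_{A_{\lambda_i}}-\lambda_i)+(\kappa_\ell*b_i-b_i)+(\nu_i-\nu)\big]\one_{\{s>\tau\}}.
\]
We integrate against $\varphi$ and sum over the cells. For the first term in the bracket, expand $\varphi$ in $y$ and use \eqref{moments}. For the second, move the convolution onto $\varphi$ and expand in $s$. Both contribute at most $C\ell^3\int_\TT r^{-d-1}\le C\ell^2$. The third contributes at most $C\ell^2\int_\TT r^{1-d}\le C\ell^2$, since $y_i$ is the center of its cell and $\nabla_y^2\nu$ is bounded.

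By the properties of \eqref{base}, the terms $E_{\lambda_i}$ contribute at most
\[
C\sum_i\ell^d\big(\ell\,|\pp_s\varphi|+\ell^2r^{-d}\big)(\tau,y_i).
\]
Near the origin, $G_\ell$ is radial up to a uniformly smooth function. On $\Gamma_\tau$ we have $\pp_sX=Vn$ and $|n\cdot(x-X)|\le C(D+r^2)$, where $D=\dist(x,\Gamma_\tau)$. Hence $|\pp_s\varphi|\le C(Dr^{-d}+r^{3/2-d})$ there, and the last sum is at most
\[
C\ell^2\int_{\Gamma_\tau}\big((D+\ell)\,r^{-d}+r^{3/2-d}\big)\le C\ell^2.
\]
The same computation with $1$ in place of $G_\ell$ bounds $\int(g_\ell-g)$. \qed

\medskip

It remains to show that the obstacle problem with $g_\ell$ has no singular points, so that the solid neither nucleates nor touches itself. Related homogenization results \cite{AK,AF} describe the free boundary at large scales. We need its regularity at the microscale and below.

\medskip

\noindent\textbf{Proof of Proposition \ref{prop:fing}. Step 1: convergence.} Let $w_\ell^0$ solve the stationary problem with $h=g_\ell-f$, and let $w_\ell$ solve \eqref{obst} with the data $g_\ell$, $w^0_\ell$. Fix $\eta\in C_c^\infty(\inte S_0)$ with integral $1$. By Lemma \ref{lem:design}(iii),
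\[
g_\ell=g+c_\ell\eta+\Delta\psi_\ell,\qquad|c_\ell|+\|\psi_\ell\|_\infty\le C\ell^2.
\]
The functions $w(0)$ and $w$ also solve their obstacle problems with $g+c_\ell\eta$ in place of $g$, since they vanish on $S_0$, where $g+c_\ell\eta>0$. Comparison, first for the stationary and then for the parabolic problem, gives $w_\ell\le w+\psi_\ell+\|\psi_\ell\|_\infty$ and $w\le w_\ell-\psi_\ell+\|\psi_\ell\|_\infty$. Thus,
\begin{equation}\label{rate}
|w_\ell-w|\le C\ell^2\;\;\text{on}\;\;[0,T_2)\times\TT.
\end{equation}
Near $S_0$ we have $g_\ell=1$ and $f=0$. By Proposition \ref{prop:known}(c), the sets $\{w_\ell^0=0\}$ are seeds converging to $S_0$ in $C^\infty$, and Lemma \ref{lem:link} applies.

The functions $u_\ell=-\pp_tw_\ell$ are non-negative, bounded and subcaloric, and they converge weakly to $U$. Near $S_0$ this remains true across $t=0$, with $U=0$ for $t<0$. By the local maximum estimate, $\limsup_\ell\sup u_\ell$ on a parabolic cylinder is at most a constant times the mean of $U$ on the doubled cylinder. So $u_\ell$ is uniformly small near $\{U=0\}$. On compact subsets of $\{w>0\}$, the differences $u_\ell-U$ are caloric with zero initial values, and hence tend to zero uniformly. Therefore,
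\begin{equation}\label{uell}
u_\ell\to U\;\;\text{uniformly on}\;\;[0,T_1]\times\TT.
\end{equation}

Let $t\le T$. For small $\ell$, we have $w_\ell(t)>0$ outside $\inte S_{T_1}$ by \eqref{rate}. In $\inte S_{T_1}\setminus K_\ell$ we have $\Delta w_\ell(t)\le0$, so $w_\ell(t)>0$ there by Lemma \ref{lem:design}(ii). Since $\nabla w_\ell$ vanishes at the zeros of $w_\ell$, Hopf's lemma excludes zeros on $\pp K_\ell$. Hence all zeros lie in $\inte K_\ell\cap\inte S_{T_1}\subset\inte\{g_\ell=1\}$.

In view of Lemma \ref{lem:link}(b), it is now enough to show that every sequence of points $(t_\ell,x_\ell)\in\pp\{w_\ell>0\}$ with $t_\ell\in[0,T]$ and $\ell\to0$ contains a regular point. We pass to subsequences freely, and assume $(t_\ell,x_\ell)\to(t_0,x_0)$. Then $x_0\in S_{t_0}$ and $U(t_0,x_0)=0$.

\medskip

\noindent\textbf{Step 2: blow-up at scale $\ell$.} For $0<r_\ell\le\ell$, put $W_\ell(s,x)=r_\ell^{-2}w_\ell(t_\ell+r_\ell^2s,x_\ell+r_\ell x)$. We have $W_\ell\ge0$, $W_\ell(0,0)=0$ and $|\Delta W_\ell|\le C$, while $\pp_sW_\ell\to0$ locally uniformly by \eqref{uell}. By Harnack's inequality and elliptic estimates, $W_\ell$ and $\nabla W_\ell$ converge locally uniformly. The limit $W=W(x)$ satisfies
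\begin{equation}\label{Weq}
W\ge0,\quad W(0)=0,\quad|\nabla W|\le C|x|,\quad\Delta W=\one_K\one_{\{W>0\}}\;\;\text{in}\;\;\R^d,
\end{equation}
where $K=\lim(K_\ell-x_\ell)/r_\ell$. We claim that $r_\ell$ and a unit vector $e$ can be chosen so that
\begin{equation}\label{goal}
\pp_e\one_K\le0,\quad\pp_eW\ge0,\quad\pp_eW\not\equiv0,\quad W>0\;\;\text{on a half-space}\;\;\{x\cdot e>C\}.
\end{equation}
Note that if $\pp_e\one_K\le0$, then $\pp_eW$ is superharmonic in $\{W>0\}$, so $\Psi:=(\pp_eW)_-$ is subharmonic in $\R^d$. By the mean value inequality on large balls,
\begin{equation}\label{liou}
\Psi\equiv0\;\;\text{if $\Psi$ is bounded and vanishes on an open cone}.
\end{equation}

Try $r_\ell=\ell$ first. By \eqref{rate}, the functions $\ell^{-2}w(t_\ell,x_\ell+\ell x)$ converge to some $P$ with $|W-P|\le C$. By \eqref{quad}, $\dist(x_\ell,S_{t_\ell})\le C\ell$. So the sets $(\Omega_{t_\ell}-x_\ell)/\ell$ converge either to a half-space $\{x\cdot e>c_1\}$, with $e$ the normal of $\Gamma_{t_0}$ at $x_0$, or to the empty set.

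Suppose the former. Then $P=0$ on $\{x\cdot e\le c_1\}$. On the rest of $\R^d$, $\Delta P$ is the limit of the rescaled $g$. This is a positive constant or, if $t_0=\tau$, possibly a positive step function of $x\cdot e$. By unique continuation, $P$ is a non-decreasing function of $x\cdot e$ whose derivative tends to $\infty$. As $W-P$ and its Laplacian are bounded, so is its gradient. Hence $\Psi$ is bounded and vanishes for large $x\cdot e$. Lemma \ref{lem:design}(i) and \eqref{liou} now give \eqref{goal}.

Suppose the latter. Then $P=0$ and $W$ is bounded. In fact, $W\equiv0$. Otherwise, translates of $W$ along a maximizing sequence would converge to a subharmonic function attaining its positive supremum, that is, to a positive constant. This contradicts \eqref{Weq} and the density property of $K$ in Lemma \ref{lem:design}(i). In this case, which occurs between the fingers far behind their tips, we pass to a smaller scale.

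\medskip

\noindent\textbf{Step 3: blow-up below scale $\ell$.} Let $\omega\in(0,1)$ be a small dimensional constant, $\theta=\omega^2/(8(2d+1))$, and
\[
r_\ell=\max\Big\{r\in(0,\ell]:\;\sup_{B_r(x_\ell)}w_\ell(t_\ell,\cdot)\ge\theta r^2\Big\}.
\]
The set on the right contains all sufficiently small $r$, by $x_\ell\in\inte K_\ell$, Proposition \ref{prop:known}(a) and \eqref{uell}. Also, $r_\ell/\ell\to0$ because the limit at scale $\ell$ vanishes. For the new limit $W$,
\[
\sup_{B_1}W=\theta,\qquad\sup_{B_r}W\le\theta r^2,\;\;r\ge1,
\]
and $K=\{x\cdot e\le c_2\}$ for a new unit vector $e$ and some $c_2\in[0,\infty]$. If $|x|\ge1$ and $B_{\omega|x|}(x)\subset K$, then $W(x)=0$ by Proposition \ref{prop:known}(a) and the choice of $\theta$. Since $W$ is subharmonic and non-zero, this excludes $c_2=\infty$. It also shows that $W$ vanishes on $\{x\cdot e\le-\omega|x|,\,|x|\ge1\}$.

In $\{x\cdot e>c_2\}$ the function $W$ is non-negative and harmonic. By the Poisson representation it grows at most linearly in non-tangential cones, so $\nabla W$ is bounded on $\{x\cdot e\ge\omega|x|\}$. Consequently, for some constant $C'$, the subharmonic function $\Psi'=(\Psi-C')_+$ is supported in $\{|x\cdot e|\le\omega|x|\}$. The mean value inequality gives $\sup_{B_r}\Psi'\le C_d\,\omega\sup_{B_{2r}}\Psi'$. We fix $\omega$ with $C_d\,\omega\le\frac14$. As $\Psi'$ grows at most linearly, iteration yields $\Psi'\equiv0$, and then $\Psi\equiv0$ by \eqref{liou}.

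Being non-zero and non-decreasing along $e$, the function $W$ is positive somewhere, and thus everywhere, in $\{x\cdot e>c_2\}$. It vanishes far down each line parallel to $e$, so $\pp_eW\not\equiv0$. We have proved \eqref{goal} in all cases.

\medskip

\noindent\textbf{Step 4: regularity.} By \eqref{goal}, the set $\{W>0\}$ is connected, and the strong maximum principle gives $\pp_eW>0$ in it. Every component of $\R^d\setminus K$ contains a ray in the direction $e$ and hence meets $\{W>0\}$. The strong maximum principle and Hopf's lemma show that $W>0$ on the closure of $\R^d\setminus K$. Thus $B_{2\varrho}\subset K$ for some $\varrho>0$, and for small $\ell$ we have $\Delta W_\ell-\pp_sW_\ell=\one_{\{W_\ell>0\}}$ in $\mathcal C_\varrho:=(-\varrho^2,\varrho^2)\times B_\varrho$.

We conclude by the directional monotonicity argument of \cite{Alt,Caf}. Let $\delta=\varrho^2/(16(2d+1))$. The set $\overline{B_\varrho}\cap\{|\nabla W|+W\ge\delta\}$ is a compact subset of $\{W>0\}$. So $A\pp_eW-|\nabla W|-W\ge-\delta$ in $B_\varrho$ for a large constant $A$. For small $\ell$ and all $|e'|\le1$, it follows that
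\[
h:=A\pp_eW_\ell+\pp_{e'}W_\ell-W_\ell\ge-2\delta\;\;\text{in}\;\;\mathcal C_\varrho.
\]
Let $(s_1,x_1)\in\mathcal C_{\varrho/2}$ with $W_\ell(s_1,x_1)>0$. The function $h+(|x-x_1|^2+s_1-s)/(2d+1)$ is caloric in $\{W_\ell>0\}\cap\big((s_1-\varrho^2/4,s_1]\times B_{\varrho/2}(x_1)\big)$ and non-negative on the parabolic boundary of this set. Hence $h(s_1,x_1)\ge0$. So $W_\ell$ is non-decreasing along an open cone of directions near the origin. A polynomial blow-up $-at+\frac12x\cdot Mx$ would then have $M=0$ and $a=1$, contradicting $u_\ell\le\|f\|_\infty<1$. By Proposition \ref{prop:known}(b), the point $(t_\ell,x_\ell)$ is regular. \qed

%%%%%%%%%%%%%
\section{Linearized problem}\label{sec:lin}
%%%%%%%%%%%%%

In this section and the next we fix a classical solution of \eqref{stefan} on $[0,T]$. Its velocity $V=\pp_nU$ is flat, and positive for $t>0$. The equation $L\rho=q$, with $L$ from \eqref{Ldef}, is ill-posed if $\rho(0,\cdot)$ is prescribed. We leave $\rho(0,\cdot)$ free.

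\begin{prop}\label{prop:lin}
\begin{enumerate}[(a)]
\item For every flat $q\in C^\infty([0,T]\times\Gamma)$ there is a smooth $\rho$ such that $L\rho=q$ and $\pp_t\rho$ is flat.
\item There is a smooth $\phi>0$ such that $L\phi>0$ on $[0,T]\times\Gamma$ and $\pp_t\phi(0,\cdot)\equiv-\theta$ for a constant $\theta>0$.
\end{enumerate}
\end{prop}

\noindent\textbf{Proof. Step 1: an identity.} On $\Gamma_t$ we have $\Delta U=\pp_tU=-V^2$, so $\pp_n^2U=-V^2-HV$ and
\[
L\rho=\pp_nv+Vv-J^{-1}\pp_t(J\rho).
\]
Write $J\dv_{\Gamma_t}(V\nabla_{\Gamma_t}b)=\dv(VA\nabla b)$, where the operators on the right are those of $\Gamma$ and $A$ is smooth and positive definite. Let $W$ be a smooth solution of $\pp_tW-\Delta W=c$ in $\Omega_t$, with a constant $c$, with $\pp_tW(0,\cdot)=0$, and with boundary values $b$. Let $\mu$ satisfy $\pp_tb=V\mu/J$, and set $\rho=\mu/J-\pp_nW$.

Since $\pp_tb=\pp_tW+V\pp_nW$, the caloric function $-\pp_tW$ equals $-V\rho$ on $\Gamma_t$. It is therefore the function $v$ in \eqref{Ldef}. Differentiating along $X$,
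\begin{align*}
J^{-1}\pp_t(J\pp_nW)&=-\pp_nv+V(\pp_n^2W+H\pp_nW)-\nabla_{\Gamma_t}V\cdot\nabla_{\Gamma_t}b\\
&=-\pp_nv-Vv-cV-J^{-1}\dv(VA\nabla b).
\end{align*}
We arrive at
\begin{equation}\label{ident}
L\big(\mu/J-\pp_nW\big)=-cV-J^{-1}\big(\pp_t\mu+\dv(VA\nabla b)\big).
\end{equation}

\smallskip

\noindent\textbf{Step 2: proof of (b).} Take $c=1$, $b=\mu=0$ and $-\Delta W(0,\cdot)=1$. This $W$ is smooth, because the front extends smoothly to $t<0$ as a stationary one. By Hopf's lemma $\pp_nW>0$, and by \eqref{ident} $L(\pp_nW)=V$. Moreover, $L(-t)-1$ and $\pp_t(\pp_nW)$ are flat. As $V>0$ for $t>0$, the function $\phi=\pp_nW-\theta t$ has the desired properties for small $\theta$.

\medskip

\noindent\textbf{Step 3: proof of (a).} It suffices to find a smooth solution of
\begin{equation}\label{system}
\pp_tb=V\mu/J,\qquad\pp_t\mu+\dv(VA\nabla b)=-Jq,\qquad b(0,\cdot)=0,\quad\mu(T,\cdot)=0.
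\end{equation}
Indeed, $b$ and $\pp_t\mu$ are then flat. So is the caloric function $W$ with zero initial values and boundary values $b$, and \eqref{ident} applies with $c=0$.

Replace $V$ in \eqref{system} by $V_\delta=V+\delta$. This gives a uniformly elliptic equation for $b$ on $[0,T]\times\Gamma$, with a Dirichlet condition at $t=0$ and a Neumann condition at $t=T$. It has a smooth solution, which we bound uniformly in small $\delta>0$. Integrating $\frac{\dd}{\dd t}\int b\mu$ we get
\[
\iint V_\delta\big(\mu^2/J+A\nabla b\cdot\nabla b\big)=\iint Jqb,
\]
and the first equation gives $\sup_t\|b\|_{L^2}^2\le C\iint V_\delta\mu^2$. So $b$ is bounded in $L^2$. By elliptic regularity, $b$ and $\mu$ are bounded in $C^\infty([t_1,T]\times\Gamma)$ for each $t_1>0$.

To treat $[0,t_1]$, fix $k\ge1$. Let $Z$ run over the products of at most $k$ members of a finite family of vector fields spanning the tangent bundle of $\Gamma$. Put $\omega=\sup_{t\le t_1}\|V_\delta(t,\cdot)\|_{C^{k+2}}$ and
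\[
D^2=\sum_Z\int_0^{t_1}\!\!\int V_\delta\big(|Z\mu|^2+|\nabla Zb|^2\big),\qquad N=\sup_{t\le t_1}\big(\|b\|_{H^k}+\|\mu\|_{H^{k-1}}\big).
\]
Since $V$ is flat, $\omega$ is as small as we wish for small $t_1$ and $\delta$. Below, $C$ is independent of $t_1$ and $\delta$, and $C_1$ is independent of $\delta$. The $L^1([0,t_1];H^k)$ norms of $V_\delta\mu/J$ and $V_\delta A\nabla b$ are at most $C(\sqrt\omega D+\omega N)$. Integrating the equation for $b$ from $0$ and that for $\mu$ from $t_1$, we find for small $\omega$ that
\begin{equation}\label{Nbound}
N\le C_1+C\sqrt\omega\,D.
\end{equation}

Now integrate $\frac{\dd}{\dd t}\int Zb\,Z\mu$ over $[0,t_1]$ and sum over $Z$. After an integration by parts the leading terms are bounded below by $D^2/C$. Commuting $Z$ with the divergence costs $CN(\sqrt\omega D+\omega N)$. Each remaining commutator term is a derivative of $V_\delta$, of order zero or more, times a smooth coefficient and two further factors. These are either $Z\mu$ and a derivative of $\mu$ of order at most $k-1$, or $\nabla Zb$ and a derivative of $b$ of order at most $k$. If at most one derivative falls on $V_\delta$, we use $V_\delta+|\nabla V_\delta|\le C\sqrt{\omega V_\delta}$, which follows from \eqref{glaeser}, and get the bound $C\sqrt\omega DN$. Otherwise the last factor has one derivative to spare, and another integration by parts gives the bound $C\omega N^2$. Altogether,
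\[
D^2\le C_1+CN+C\sqrt\omega\,DN+C\omega N^2.
\]
For small $\omega$, this and \eqref{Nbound} bound $N$. As $k$ is arbitrary and the equations control the time derivatives, we may let $\delta\downarrow0$. \qed

%%%%%%%%%%%%%
\section{Solving the regularized problem}\label{sec:reg}
%%%%%%%%%%%%%

\begin{prop}\label{prop:shadow}
Let a classical solution of \eqref{stefan} on $[0,T]$ with temperature $U$ and a neighborhood $\mathcal N$ of its seed be given. For every small enough $\veps>0$, there is a non-empty open set of seeds in $\mathcal N$ for which \eqref{reg} is uniquely solvable on $[0,T]$ and $\|u_\veps-U\|_\infty\le C\veps$. The constant $C$ does not depend on $\veps$.
\end{prop}

Perturbations of the interface in \eqref{reg} can grow like $e^{Ct/\veps}$, so an expansion in $\veps$ does not control the initial value problem. We start from an approximate solution of high order, as in \cite{Gre}, but prescribe the correction to the interface at time $T$ and the correction to the temperature at time $0$. The function $\phi$ of Proposition \ref{prop:lin} provides a barrier for this forward-backward problem.

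\medskip

\noindent\textbf{Proof. Step 1: approximate solution.} Choose an integer $k\ge4$ such that $\mathcal N$ contains all seeds that are sufficiently $C^k$-close to $S_0$. Put $j=k+\frac12$ and $\delta=\veps^{k+8}$.

Displace the front normally by $\sum_{i=1}^N\veps^i\rho_i$, where the $\pp_t\rho_i$ are flat. Let $\wt V$ be the resulting velocity, which is flat. Let $\wt u$ be the caloric function in the resulting liquid domain $\wt\Omega_t$ with initial values $f$ and boundary values $\veps\wt V$. The defect
\[
\mathcal E=\pp_n\wt u-(1-\veps\wt V)\wt V
\]
is smooth in $(\veps,t,y)$, is flat, and vanishes at $\veps=0$. Adding the term $\veps^i\rho_i$ changes it by $\veps^iL\rho_i+O(\veps^{i+1})$. By Proposition \ref{prop:lin}(a) we can choose $\rho_1,\ldots,\rho_N$ successively so that $\mathcal E=O(\veps^{N+1})$ in $C^\infty$. We take $N=k+10$.

From now on $\wt X$ is the normal parametrization of the displaced front and $n$ is its normal. Extend this front to $t\in[-1,0]$ as a stationary one. Extend $\wt u$ smoothly across the interface, in such a way that it vanishes near the interface for $t\le0$. On the interface, define
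\[
a=\pp_n\wt u,\qquad b=(1-2\veps\wt V)\,a-\veps\,\pp_n^2\wt u.
\]
Each of $a$, $b$, $\wt V$ equals $V$ plus $\veps$ times a smooth function of $(\veps,t,y)$ that vanishes at $t=0$. Since $V>0$ for $t>0$, and by \eqref{glaeser}, we have uniformly on $[0,T]\times\Gamma$
\begin{equation}\label{coef}
a\ge V-C\veps,\qquad b\ge V/2-o(\veps),\qquad|\nabla\wt V|\le C(\sqrt V+\veps).
\end{equation}

\smallskip

\noindent\textbf{Step 2: equations for the correction.} We seek the interface in the form $\wt X-mn$. Extend the map $\wt X\mapsto\wt X-mn$ to a diffeomorphism $\Theta_t$ by a fixed cutoff in a thin tubular neighborhood, and let $v=(u_\veps-\wt u)\circ\Theta_t$. With $B=\nabla n$ the shape operator and $P=(I-mB)^{-1}\nabla m$, the new interface has the normal and the velocity
\[
\frac{n+P}{\sqrt{1+|P|^2}}\qquad\text{and}\qquad\frac{\wt V-\pp_tm+m\nabla\wt V\cdot P}{\sqrt{1+|P|^2}}.
\]
Gradients of boundary functions are now taken on the displaced interface. On the new interface $u_\veps=\veps\wt V-am+v+O(m^2)$. The boundary conditions in \eqref{reg} are equivalent to $\veps\pp_nu_\veps=u_\veps(1-u_\veps)$ and $\veps V_\veps=u_\veps$. Hence \eqref{reg} becomes
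\begin{align}
\pp_tv-\Delta v&=Q_1&&\text{in}\;\;\wt\Omega_t,\label{e1}\\
\mathcal Bv:=(1-2\veps\wt V)v-\veps\pp_nv&=bm+\veps^2\nabla\wt V\cdot\nabla m+\veps\mathcal E+Q_2&&\text{on}\;\;\pp\wt\Omega_t,\label{e2}\\
-\veps\pp_tm+am&=v+Q_3(m,\nabla m,v)&&\text{on}\;\;\pp\wt\Omega_t.\label{e3}
\end{align}
Here $Q_1$ depends on $(m,\pp_tm,\nabla m,\nabla^2m,\nabla v,\nabla^2v)$ and $Q_2$ on $(m,\nabla m,v,\nabla v)$. All three $Q$'s are smooth in their arguments, the base point and $\veps$, and vanish to second order when the arguments vanish. For $Q_1$ this uses that $(\pp_t-\Delta)\wt u$ vanishes to infinite order on the closure of the liquid domain. We always take $v=0$ and $m$ independent of $t$ for $t\le0$. The equations then hold for $t\le0$, so no compatibility conditions arise.

\medskip

Let $\|\cdot\|_{i,t}$ be the $C^i$ norm over the time interval $[-1,t]$, computed after dilating space by $1/\veps$ and time by $1/\veps^2$. Let $\|\cdot\|_i=\|\cdot\|_{i,T}$, and let $[\,\cdot\,]_i$ be the corresponding spatial norm. For non-integer $i>2$, we recall that
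\begin{equation}\label{aniso}
\|m\|_{i,t}\le C\sup_{s\le t}\,[m(s)]_i+C\|\veps^2\pp_tm\|_{i-2,t}.
\end{equation}
If $\pp_tv-\Delta v=F$ and $\mathcal Bv=G$, the maximum principle gives $|v|\le T\|F\|_\infty+2\|G\|_\infty$. Local Schauder estimates in the dilated variables then give $\|v\|_{i,t}\le C(\|F\|_{i-2,t}+\|G\|_{i-1,t})$, uniformly in $\veps$. Further, when $\|m\|_{i,t}+\|v\|_{i,t}\le\veps^5$,
\begin{equation}\label{Qest}
\|Q_1\|_{i-2,t}+\|Q_2\|_{i-1,t}+\|Q_3\|_{i-1,t}\le C\veps^{-4}\big(\|m\|_{i,t}+\|v\|_{i,t}\big)^2,
\end{equation}
with the analogous bound for differences. Let $i\in\{\frac52,\frac72,j\}$ and $\|m\|_{i,t}\le\veps^7$. By the contraction principle, \eqref{e1}--\eqref{e2} has a unique solution $v[m]$ on $[-1,t]$ with $\|v[m]\|_{i,t}\le\veps^6$, and
\begin{equation}\label{vlip}
\|v[m]\|_{i,t}\le C(\|m\|_{i,t}+\delta),\qquad\|v[m]-v[m']\|_{i,t}\le C\|m-m'\|_{i,t}.
\end{equation}

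For a large constant $K$, consider the convex set
\[
\mathcal M=\big\{m:\;|m|\le\delta\phi\;\;\text{on}\;\;[0,T]\times\Gamma,\;\;\|m\|_j\le K\delta\big\}.
\]
Given $m\in\mathcal M$, let $v=v[m]$, and let $\wh m$ solve \eqref{e3} with this $v$ backward in time from $\wh m(T,\cdot)=0$. In Steps 3--5 we show that $\wh m$ exists and lies in $\mathcal M$. The constants $C$ do not depend on $K$, and $\veps$ is small depending on $K$.

\medskip

\noindent\textbf{Step 3: a barrier for $v$.} Let $v_0$ be the caloric function in $\Omega_t$ with zero initial values and boundary values $V\phi$. The inequality $L\phi>0$ reads $\pp_nv_0-\phi\,\pp_n^2U<-\pp_t\phi$. At $t=0$ its two sides are $0$ and $\theta$. So there are $c_0>0$ and a smooth $z$, equal to $\theta/2$ near $t=0$, with
\begin{equation}\label{zdef}
\pp_nv_0-\phi\,\pp_n^2U+2c_0\le z\le-\pp_t\phi-2c_0.
\end{equation}
Let $\bar v$ be caloric in $\wt\Omega_t$ with initial value $\veps\theta/2$ and boundary values $a\phi+\veps z$. It depends smoothly on $\veps$ and equals $v_0$ at $\veps=0$. Therefore,
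\begin{equation}\label{Bbar}
\mathcal B\bar v=b\phi+\veps\big(z+\phi\,\pp_n^2U-\pp_nv_0\big)+O(\veps^2)\ge b\phi+c_0\veps.
\end{equation}

The gradient term in \eqref{e2} is a priori as large as the margin in \eqref{Bbar}, multiplied by $\delta$. To absorb it, let $h=\delta\phi\mp m\ge0$. Since $|\nabla^2h|\le CK\delta\veps^{-2}$, the bounds \eqref{glaeser} and \eqref{coef} give
\[
\veps^2|\nabla\wt V||\nabla h|\le C\veps\sqrt{K\delta Vh}+CK\veps^2\delta\le\tfrac12Vh+CK\veps^2\delta\le bh+o(\veps)\delta.
\]
Consequently,
\[
\pm\big(bm+\veps^2\nabla\wt V\cdot\nabla m\big)=\delta b\phi+O(\veps^2\delta)-\big(bh+\veps^2\nabla\wt V\cdot\nabla h\big)\le\delta b\phi+o(\veps)\delta.
\]
By \eqref{Qest}, \eqref{vlip} and the choice of $N$, the norms $\|Q_1\|_{j-2}$, $\|Q_2\|_{j-1}$ and $\|\veps\mathcal E\|_{j-1}$ are at most $\veps^2\delta$. The maximum principle and \eqref{Bbar} now yield
\begin{equation}\label{vsup}
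|v|\le\delta(\bar v+\veps^2t),\quad t\in[0,T].
\end{equation}

\smallskip

\noindent\textbf{Step 4: H\"older bounds.} Fix a boundary point $(t,y)$, write $V=V(t,y)$, and consider a neighborhood of the point of unit size in the dilated variables. There, $|v|\le C\delta(V+\veps)$ by \eqref{vsup}. The local norms of $b$ are at most $C(V+\veps)$. By \eqref{coef}, those of $\veps\nabla\wt V$ are at most $C\veps(\sqrt V+\veps)\le C\sqrt\veps\,(V+\veps)$. The local Schauder estimate for \eqref{e1}--\eqref{e2} thus bounds the dilated $C^j$ norm of $v$ near $(t,y)$ by
\begin{equation}\label{vloc}
C\,(V(t,y)+\veps)\,M,\qquad\text{where}\;\;M:=\delta+\|m\|_{j-1}+\sqrt\veps\,\|m\|_j.
\end{equation}

Equation \eqref{e3} is a first-order equation for $\wh m$ whose Hamiltonian is $C^j$ in $y$. The method of characteristics gives a solution of class $C^j$ in $y$ as long as $[\wh m(t)]_j\le2K\delta$. On such a time interval, let $\mathcal D$ be a product of at most $k$ smooth vector fields on $\Gamma$, each multiplied by $\veps$. Then $p=\mathcal D\wh m$ satisfies
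\[
-\veps(\pp_tp+\xi\cdot\nabla p)+ap=\mathcal Dv+R
\]
along characteristics. Here $\veps\xi$ is the derivative of $Q_3$ in its gradient argument, so that $|\xi|+|\nabla\xi|\le\veps^2$. The remainder $R$ collects the commutator of $\mathcal D$ with $a$ and the other terms coming from $Q_3$. Each dilated derivative of $a$ is $O(\veps)$, and hence $[R(t)]_{1/2}\le C\veps([\wh m(t)]_j+\delta)$. The flow $Y_t$ of $\xi$ with $Y_T=\mathrm{id}$ is uniformly bi-Lipschitz and moves points by $O(\veps^2)$. We have
\[
p(t,Y_t)=\frac1\veps\int_t^TE(t,s)\,(\mathcal Dv+R)(s,Y_s)\,\dd s,\qquad E(t,s)=\exp\Big(\!-\frac1\veps\int_t^sa(r,Y_r)\,\dd r\Big).
\]
As functions of the starting point $y$, these kernels satisfy $|\veps\nabla_yE|\le CE$. By \eqref{coef},
\[
E\le C,\qquad\frac1\veps\int_t^TE(t,s)\,(V(s,y)+\veps)\,\dd s\le C.
\]
Together with \eqref{vloc}, this gives $[\wh m(t)]_j\le CM+C\int_t^T[\wh m(s)]_j\,\dd s$. So $[\wh m(t)]_j\le CM$ by Gronwall's lemma. Since $\veps^2\pp_t\wh m=\veps(a\wh m-v-Q_3)$, repeated use of \eqref{aniso} upgrades this to a bound $CM$ on the dilated $C^j$ norm in space and time.

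\medskip

\noindent\textbf{Step 5: the fixed point.} By interpolation, $\|m\|_{j-1}\le\gamma K\delta+C_\gamma\delta$ for every $\gamma>0$. Choosing first $\gamma$ small, then $K$ large, and then $\veps$ small, we make the final bound of Step 4 at most $K\delta$. So $\wh m$ exists on all of $[-1,T]$, and $\|\wh m\|_j\le K\delta$. It is independent of $t$ for $t\le0$, where $a$, $v$ and $Q_3$ vanish. By \eqref{zdef}, \eqref{vsup} and \eqref{Qest},
\[
(-\veps\pp_t+a)(\delta\phi)\ge\delta\bar v+2c_0\veps\delta\ge|v|+|Q_3|\;\;\text{on}\;\;[0,T]\times\Gamma.
\]
Comparison for the ordinary differential operator $-\veps\pp_t+a$, backward from $T$, gives $|\wh m|\le\delta\phi$. Thus $\wh m\in\mathcal M$.

The set $\mathcal M$ is compact in the uniform topology. By compactness and the uniqueness of $v[m]$ and $\wh m$, the map $m\mapsto\wh m$ is continuous in that topology. Schauder's theorem provides a fixed point $m^*$. The pair $(m^*,v[m^*])$ solves \eqref{e1}--\eqref{e3}, and $\|m^*(0,\cdot)\|_{C^k(\Gamma)}\le CK\veps^8$.

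\medskip

\noindent\textbf{Step 6: nearby seeds and uniqueness.} Now fix $\veps$ and let $i=\frac72$. For $m$ close to $m^*$ in $C^i$ and $m_0$ close to $m^*(0)$ in $C^i(\Gamma)$, let $\check m$ solve \eqref{e3} with $v=v[m]$ forward in time from $\check m(0)=m_0$. Put $\mu=\check m-m^*$ and $\eta=v[m]-v[m^*]$. Then $\pp_t\mu$ is a function of $(t,y,\mu,\nabla\mu,\eta)$ that vanishes at $(\mu,\nabla\mu,\eta)=0$. It is smooth in these three arguments, and of class $C^i$ in $y$ because $m^*\in C^{i+1}$. Differentiating and integrating along characteristics as in Step 4, we get
\[
[\mu(t)]_i\le C_\veps[\mu(0)]_i+C_\veps\int_0^t[\eta(s)]_i\,\dd s,
\]
as long as these quantities are small. In addition, $\|\veps^2\pp_t\mu\|_{i-2,t}\le C\veps(\|\mu\|_{i,t}+\|\eta\|_{i,t})$. With \eqref{aniso} and \eqref{vlip}, and since $\veps$ is small, this yields
\begin{equation}\label{forward}
\|\check m-m^*\|_{i,t}\le C_\veps[m_0-m^*(0)]_i+C_\veps\int_0^t\|m-m^*\|_{i,s}\,\dd s+\tfrac14\|m-m^*\|_{i,t}.
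\end{equation}
Let $\gamma=4C_\veps[m_0-m^*(0)]_i$ be small. By \eqref{forward}, the map $m\mapsto\check m$ preserves the set of $m$ with $\|m-m^*\|_{i,t}\le\gamma e^{4C_\veps t}$ for all $t\in[0,T]$. Schauder's theorem gives a solution $m_1\in C^{7/2}$ of \eqref{e1}--\eqref{e3} with $m_1(0)=m_0$. The smooth functions $m_0$ that are sufficiently $C^k$-close to $m^*(0)$ define a non-empty open set of seeds in $\mathcal N$. For these, the interface is within $C\veps$ of $\Gamma_t$ and $u_\veps=\wt u+O(\veps^6)$ in the liquid. Hence $\|u_\veps-U\|_\infty\le C\veps$.

Finally, suppose another solution with the same seed agrees with this one up to a time $t_0\ge0$. For slightly longer it is described by a pair $(m_2,v_2)$ close to $(m_1,v[m_1])$ in $C^{5/2}$. The extension to $t\le0$ preserves this class, because $\pp_tm_2$ and $\pp_tv_2$ vanish at $t=0$. So $v_2=v[m_2]$. The estimate \eqref{forward} holds with $i=\frac52$ and with $m_1$ in place of $m^*$. Applying it to $m=\check m=m_2$, we obtain $m_2=m_1$ beyond $t_0$ from Gronwall's lemma. \qed

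%%%%%%%%%%%%%
\section{Generic seeds}
%%%%%%%%%%%%%

The openness in Proposition \ref{prop:shadow} lets us dispense with the perturbation of the seed.

\begin{prop}\label{prop:baire}
There is a dense $G_\delta$ set $\mathcal G\subset\mathcal S$ as in Theorem \ref{thm:main}(b).
\end{prop}

\noindent\textbf{Proof.} For each rational $T'>0$, fix a countable dense subset of $C([0,T']\times\TT)$. For $F$ in this subset and $k\in\mathbb N$, consider the seeds for which there is an $\veps<1/k$ such that \eqref{reg} is uniquely solvable on $[0,T']$ and $\|u_\veps-F\|_\infty<1/k$. Let $O(T',F,k)$ be the interior of this set of seeds. The boundary of an open set is closed and nowhere dense. Hence
\[
\mathcal G=\mathcal S\setminus\bigcup_{T',F,k}\pp O(T',F,k)
\]
is a dense $G_\delta$ set.

Let $S\in\mathcal G$, let $U$ be the temperature of an admissible front on $[0,T]$ starting from $S$, and let $k\in\mathbb N$. Lemma \ref{lem:strict} gives a rational $T'>T$ and an admissible front on $[0,T']$ starting from $S$, whose temperature $U'$ is within $1/k$ of $U$ on $[0,T]\times\TT$. Pick $F$ with $\|F-U'\|_\infty<1/k$. By Propositions \ref{prop:fing} and \ref{prop:shadow}, every neighborhood of $S$ meets $O(T',F,k)$. As $S$ is not a boundary point of this set, it belongs to it. So, for some $\veps_k<1/k$, the problem \eqref{reg} with the seed $S$ is uniquely solvable on $[0,T]$ and $\|u_{\veps_k}-U\|_\infty<3/k$. Passing to a decreasing subsequence proves \eqref{convu}, and Proposition \ref{prop:nec} gives \eqref{convchi}. \qed

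\medskip

\noindent\textbf{Proof of Corollary \ref{cor}.} For (a), take $S_t=\{\dist(\cdot,S)\le ct\}$. Since $\pp_nU$ is flat, we have $0<\pp_nU<c$ for small $t>0$, and Theorem \ref{thm:main}(b) applies.

\medskip

For (b), fix $\gamma>0$. The cut locus of $\pp S$ in $\TT\setminus S$ is a null set, and the distance to it along the normals is a positive continuous function on $\pp S$. Let $r>0$ be a smooth function slightly below that distance, and define $\sigma(y+s\,r(y)n(y))=s$ for $y\in\pp S$ and $0\le s\le1+\eta$, with a small $\eta>0$. Then $\sigma$ is smooth, $\nabla\sigma\ne0$, and we can arrange that the complement of $S\cup\{\sigma\le1\}$ has measure less than $\gamma$. We claim that the front
\[
S_t=S\cup\{\sigma\le t/\theta\},\quad t\in[0,\theta],
\]
whose velocity is $V=1/(\theta|\nabla\sigma|)$, is admissible for small $\theta>0$.

Choose $\|f\|_\infty<M<1$, and put
\[
\lambda=\frac1{M|\nabla\sigma|^2},\qquad\xi=\frac{\lambda\,(\sigma-t/\theta)}\theta,\qquad\bar U=M(1-e^{-\xi})
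\]
in the strip $0\le\sigma-t/\theta\le\eta$. There,
\[
(\pp_t-\Delta)\bar U=Me^{-\xi}\,\theta^{-2}\big(\lambda(1/M-1)+O(\eta+\theta)\big)\ge0
\]
for small $\eta$ and $\theta$. At $t=0$, the function $f$ vanishes in the strip if $\eta$ is small. On the outer side of the strip, $\bar U\ge\|f\|_\infty$ once $\theta$ is small. Hence $U\le\bar U$ and $\pp_nU\le\pp_n\bar U=V$, as claimed.

Since $\|U(\theta,\cdot)\|_{L^1}<\gamma$, Theorem \ref{thm:main}(b) provides $\theta<\gamma$ and $\veps<\gamma$ for which \eqref{reg} is uniquely solvable on $[0,\theta]$ and $\|u_\veps(\theta,\cdot)\|_{L^1}<2\gamma$. Letting $\gamma\downarrow0$ we obtain the sequences $t_k$ and $\veps_k$. The convergence of the solid to $\one_S+f$ follows from \eqref{balance}. \qed

\bigskip

\end{document}
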